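\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\di}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\TV}{TV}

\title[Hyper-viscosity vs. convex nonlinearity]{Hyper-viscosity vs. convex nonlinearity:\\ from a weighted energy bound to\\ uniform $BV$ regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35L65, 35K30, 35B45, 35B65}
\keywords{Burgers' equation, hyper-viscosity, total variation, regularizing effect, Hopf--Lax formula, error estimates}

\begin{document}
\begin{abstract}
We study one-dimensional conservation laws with a uniformly convex flux of quadratic growth, regularized by the hyper-viscosity $\nu(-\di_x^2)^s$, $s\ge2$. The prototype is the hyper-viscous Burgers' equation. These equations have neither a maximum principle nor an $L^1$ contraction. We prove that the amplitude and the total variation of a solution nevertheless stay below a fixed multiple of their initial values, and that bounded data acquire bounded variation at Oleinik's rate $1/t$. The constants are independent of $\nu$, of time and of the size of the data. For such fluxes this removes the boundedness hypothesis from Tadmor's convergence theorem, and it gives the optimal $L^1$ error bound $C(\nu t)^{1/2s}\TV(u_0)$. The main tool is an energy functional weighted by the primitive of the solution, which yields a gradient estimate from a one-sided bound on that primitive.
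\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:1}

We start from the linear equation
\[
u_t+\nu\D u=0,\qquad \D:=(-\di_x^2)^s,\qquad x\in\R .
\]
Its solution is $u(t)=k_{\nu t}*u_0$, where $\widehat{k_t}(\xi)=e^{-t\xi^{2s}}$. With $\kappa:=\|k_1\|_{L^1}$ we therefore have
\begin{equation}\label{lin}
\begin{gathered}
\|u(t)\|_{L^\infty}\le\kappa\|u_0\|_{L^\infty},\qquad \TV(u(t))\le\kappa\TV(u_0),\\
\|u(t)-u_0\|_{L^1}\le C(\nu t)^{1/2s}\TV(u_0).
\end{gathered}
\end{equation}
If $s=1$ the kernel is positive and $\kappa=1$. The bounds \eqref{lin} then survive the addition of a convection term, with the inviscid solution replacing $u_0$ on the left of the last one. This is the $BV$ theory of Oleinik, Kruzhkov and Kuznetsov \cite{Ol,Kr,Ku}. If $s\ge2$ the kernel has zero second moment, so it changes sign and $\kappa>1$. An argument which treats convection as a perturbation now loses a fixed factor on each viscous time interval, and the number of these intervals diverges as $\nu\to0$.

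This paper shows that the losses do not accumulate when the flux is convex. We consider
\begin{subequations}\label{eqs}
\begin{equation}\label{eq}
u_t+f(u)_x+\nu\D u=0,\qquad u(\cdot,0)=u_0\in L^\infty(\R),
\end{equation}
where $s\ge2$ is an integer and $f$ is a smooth function with
\begin{equation}\label{flux}
1\le f''\le b .
\end{equation}
\end{subequations}
Burgers' equation is the case $f(u)=u^2/2$. Theorems \ref{thm:main} and \ref{thm:limit} extend all three bounds in \eqref{lin} to \eqref{eqs}, with constants depending only on $s$ and $b$. In particular,
\begin{equation}\label{introtv}
\TV(u(t))\le C\TV(u_0)\qquad\text{for all } t>0,\ \nu>0 .
\end{equation}
The nonlinearity also has a regularizing effect which is uniform in $\nu$. For instance, every $L$-periodic solution obeys $\int_0^L|u_x(x,t)|\,dx\le CL/t$, whatever its initial data.

Biswas and Tadmor \cite{BT} studied the competition between a dissipation $(-\Delta)^\vartheta$ and a general quadratic nonlinearity, and controlled all derivatives of the solution by one infinite order energy functional. Their general theorems assume small data in a critical norm, or a critical decay bound on which the weights then depend. In both cases dissipation absorbs the nonlinearity. We ask what remains of the regularizing effect at arbitrarily large Reynolds number, where shocks form.

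The closest earlier result is due to Tadmor \cite{T04}; see \cite{T93} for its counterpart for spectral methods. He proved by compensated compactness that, for a convex flux, solutions of \eqref{eq} converge to the entropy solution \emph{provided they are uniformly bounded}, and he pointed out that the monotonicity behind the $BV$ theory is lost for $s>1$. For $s=2$ and the quadratic flux, space-time Besov estimates were obtained by Otto \cite{Ot} and by Goldman, Josien and Otto \cite{GJO}, in connection with the Kuramoto--Sivashinsky equation; see also \cite{GO,IKX}. At the inviscid scaling these involve one third of a derivative, which is the most that finite entropy production can give \cite{DW}. Uniform $BV$ bounds without a comparison principle are known for hyperbolic systems with second order viscosity and data of small variation \cite{BB}. We know of no published $L^\infty$ or $BV$ bound for \eqref{eqs} which is uniform in $\nu$, even for Burgers' equation.

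Our argument works with the primitive $h$ of $u$. An energy functional weighted by a decreasing function of $h$ shows that $u$ is regular wherever $h$ is nearly touched from below by a plane. At such points the hyper-viscous term has a limited effect. This lets us compare $h$ with the Hopf--Lax formula, with errors governed by the local size of the solution, and these errors can be summed.

Section \ref{sec:2} presents the weighted energy in the simplest case. The main results are stated in Section \ref{sec:3}. In Section \ref{sec:4} they are applied to the vanishing hyper-viscosity limit and to higher-order regularity. Section \ref{sec:5} contains the proofs, and the Appendix collects the standard parabolic facts which they use.

\section{Fourth order Burgers' equation: a warm-up for the weighted energy}\label{sec:2}

Let $u=h_x$, where $h$ is a smooth periodic solution of
\begin{equation}\label{b4}
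h_t+\tfrac12h_x^2+h_{xxxx}=0 .
\end{equation}
Convection makes no contribution to the usual energy balance. It becomes coercive once the energy is weighted so as to favor the low values of $h$.

\begin{theorem}\label{thm:warm}
There is $c>0$ such that, if $\beta>0$ and $\beta^3\|u(t)\|_{L^\infty}^2\le c$, then
\[
\frac{d}{dt}\int e^{-\beta h}u^2\,dx\le-\int e^{-\beta h}\Big(u_{xx}^2+\frac{\beta}{12}u^4\Big)dx .
\]
\end{theorem}

\begin{proof}
Put $G=e^{-\beta h}$. Integration by parts gives
\[
\frac12\frac{d}{dt}\int Gu^2=-\frac\beta{12}\int Gu^4-\int Gu_{xx}^2+\int Gu_{xx}\Big(2\beta uu_x-\frac{\beta^2}2u^3\Big).
\]
Let $X,W,Z$ be the norms of $u_{xx}$, $\beta uu_x$, $\beta^2u^3$ in $L^2(G\,dx)$. Another integration by parts shows that $3W^2=\beta^2\int G(u^3)_xu_x\le Z(X+W)$. The last integral above is thus at most $X(2W+Z/2)\le X^2/2+CZ^2$. Finally, $Z^2\le c\beta\int Gu^4$.
\end{proof}

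\begin{remark}
The quartic term is the one in Tartar's div-curl argument \cite{Ta}. De Lellis, Otto and Westdickenberg \cite{DOW} used it to pass from a single entropy inequality for $u$ to the viscosity property of $h$. The drawback of Theorem \ref{thm:warm} is that $\beta$ depends on the global amplitude. Below we use an algebraic weight, for which $u$ needs to be controlled only in terms of $h$.
\end{remark}

\section{Main results --- uniform amplitude and variation bounds}\label{sec:3}

Throughout, $C$ and $c$ denote positive constants depending only on $s$ and $b$; any further dependence is shown by a subscript. We set
\[
p:=2s-1,\qquad q:=2s-2 .
\]

\begin{theorem}\label{thm:main}
For every $\nu>0$ and $u_0\in L^\infty(\R)$, the solution of \eqref{eqs} exists globally, and the following hold for all $t>0$.
\begin{itemize}
\item[(i)] $\|u(t)-\xi\|_{L^\infty}\le C\|u_0-\xi\|_{L^\infty}$ for every $\xi\in\R$.
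\item[(ii)] For every bounded interval $J$,
\[
\int_J|u_x(x,t)|\,dx\le C\Big(\frac{|J|}{t}+\osc u_0\Big).
\]
\item[(iii)] $\TV(u(t))\le C\TV(u_0)$.
\end{itemize}
\end{theorem}

\begin{remark}\label{rem:main}
(a) If $u_0$ is $L$-periodic, apply (ii) to $J=[0,nL]$ and let $n\to\infty$. This gives
\begin{equation}\label{per}
\osc u(t)\le\int_0^L|u_x(x,t)|\,dx\le \frac{CL}{t} .
\end{equation}

(b) The lower bound $1$ in \eqref{flux} is a normalization of $u$. A flux with merely $f''>0$ can be modified outside a compact interval so that $f''$ is bounded above and below. Hence Theorems \ref{thm:main} and \ref{thm:limit} apply to all the uniformly bounded families considered in \cite{T04}, with constants depending on $f$ and on the bound. By (i), boundedness is automatic when $\osc u_0$ is small. We do not prove (i) for large data without \eqref{flux}, and we do not treat fractional $s$.
\end{remark}

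The change $u\mapsto u(\nu^{1/p}x,\nu^{1/p}t)$ reduces matters to $\nu=1$. To state the estimate behind Theorem \ref{thm:main}, we take $\nu=1$ and data which are smooth with bounded derivatives. The primitive $h$ of $u$, with data $h_0(x)=\int_0^xu_0$, solves
\begin{equation}\label{hj}
h_t+f(h_x)+\D h=0 .
\end{equation}
A \emph{plane of slope $\xi$} is a solution of the form $P(x,t)=\text{const}+\xi x-f(\xi)t$. The \emph{cylinder} of radius $R$, slope $\xi$ and vertex $(x_0,t_0)$ is
\[
Q_R=\{(x,t):\ |x-x_0-f'(\xi)(t-t_0)|\le R,\ \ t_0-R^{2s}\le t\le t_0,\ \ t\ge0\}.
\]
We call it \emph{admissible} if it does not meet the initial line, or if $\osc u_0\le R^{-p}$ on its intersection with that line. A smaller cylinder of the same slope inside an admissible one is admissible.

\begin{theorem}\label{thm:grad}
For every $\eta>0$ there is $K_\eta$ with the following property. If $Q_R$ is admissible, $P$ is a plane of the same slope $\xi$, and $h\ge P$ in $Q_R$, then at the vertex
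\[
|u-\xi|^{q/p}\le\eta\,(h-P)+(K_\eta/R)^q .
\]
\end{theorem}

No upper bound on $h$ or $|u|$ enters the constants. In this respect the theorem resembles the Li--Yau estimate \cite{LY} for positive solutions of the heat equation.

\section{Applications --- inviscid limit and higher-order regularity}\label{sec:4}

\subsection{Vanishing hyper-viscosity}
Let $\cS_t$ be the entropy solution operator of $u_t+f(u)_x=0$, and let $u^\nu$ be the solution of \eqref{eqs}.

\begin{theorem}\label{thm:limit}
Let $u_0\in L^\infty(\R)$ and $t>0$.
\begin{itemize}
\item[(i)] $u^\nu(t)\to\cS_tu_0$ in $L^1_{loc}(\R)$ as $\nu\to0$, and for every bounded interval $J$,
\[
\Big|\int_J\big(u^\nu(t)-\cS_tu_0\big)\,dx\Big|\le C\nu^{1/p}(\osc u_0)^{q/p}.
\]
\item[(ii)] $\|u^\nu(t)-\cS_tu_0\|_{L^1(\R)}\le C(\nu t)^{1/2s}\TV(u_0)$.
\end{itemize}
\end{theorem}

\begin{remark}
Part (ii) is the analogue of Kuznetsov's estimate \cite{Ku}. It is sharp up to the constant: for a step of height $\delta\to0$, the rescaled solution $u^\nu/\delta$ tends to a translate of the solution of the linear equation. The same example shows that the constant in \eqref{introtv} is at least $\kappa>1$. The bound in (i) is uniform in time. Measuring the error through primitives is in the spirit of Nessyahu and Tadmor \cite{NT}, whose theory assumes a one-sided Lipschitz bound.
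\end{remark}

\subsection{Burgers' equation: all derivatives}
We next bound an infinite order energy functional of the kind introduced in \cite{BT}. The data are of any size, and the weights $\alpha_n$ do not depend on them.

\begin{theorem}\label{thm:higher}
Let $f(u)=u^2/2$. There are $\alpha_n>0$, depending only on $n$ and $s$, such that for all nonconstant $u_0\in BV(\R)$ and all $\nu,t>0$,
\[
\sum_{n=1}^\infty\alpha_n\eps^{2n-1}\|\di_x^nu(t)\|_{L^2}^2\le MV,\qquad \eps:=\min\big\{(\nu t)^{1/2s},(\nu/M)^{1/p}\big\},
\]
where $M=\osc u_0$ and $V=\TV(u_0)$. For bounded $L$-periodic data the same holds on one period with $M=V=L/t$.
\end{theorem}

The first value of $\eps$ gives the parabolic time weights of \cite{BT}; the second is the width of a shock. Once the second applies, the term $n=s$ bounds the rate of energy dissipation at each instant, $\nu\|\di_x^su(t)\|_{L^2}^2\le CM^2V$, uniformly in $\nu$.

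\section{Proofs of main results}\label{sec:5}

We take $\nu=1$. By \S\ref{A1} we may assume that $u_0$ is smooth with bounded derivatives. Given a vertex $(x_0,t_0)$, a plane $P$ of slope $\xi$ and $r>0$, the function
\begin{equation}\label{sym}
r^q\,(h-P)\big(x_0+rx+f'(\xi)r^{2s}t,\ t_0+r^{2s}t\big)
\end{equation}
solves \eqref{hj} with the flux $v\mapsto r^{2p}[f(\xi+r^{-p}v)-f(\xi)-f'(\xi)r^{-p}v]$, which again satisfies \eqref{flux}. Admissibility is preserved. To \emph{normalize} means to apply \eqref{sym}; afterwards the vertex is the origin, $P=0$ and $f(0)=f'(0)=0$. The estimates of Sections \ref{sec:3} and \ref{sec:4} are invariant under this scaling.

We write
\[
\av h_r(x,t)=\int h(x+ra,t)\rho(a)\,da,
\]
where $\rho$ is the probability density proportional to $(1-a^2)_+^{4s}$.

\subsection{The gradient estimate}

\begin{proof}[Proof of Theorem \ref{thm:grad}]
We may take $\eta$ small.

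\emph{Step 1: choice of a point.} This is a standard device, cf.\ \cite{PQS}. Normalize, and put
\[
d=R-\max\{|x|,|t|^{1/2s}\},\qquad K=\max_{Q_R}\ d\,\big(|u|^{q/p}-\eta h\big)_+^{1/q}.
\]
It suffices to bound $K$, so assume that $K$ is large. Move the origin to a point where the maximum is attained, and rescale so that $|u(0,0)|=1$. This leaves $K$ unchanged. At the origin $\eta h+(K/d)^q=1$, so $\eta h\le1$ and $d\ge K$ there.

Let $\lambda=K/4$. The cylinder $Q_{2\lambda}$ with vertex at the new origin lies in the old cylinder, and $d\ge K/2$ on it. Thus it is admissible, and
\begin{equation}\label{boot}
h\ge0,\qquad |u|^{q/p}\le\eta h+2^q\qquad\text{in }Q_{2\lambda}.
\end{equation}
In particular $|u|\le C$ wherever $\eta h\le2$. By \eqref{osc} and continuity, first along $t=0$ and then backward in time,
\begin{equation}\label{unit}
\eta h\le1+C\eta<2\quad\text{and}\quad |u|\le C\qquad\text{in }Q_1 .
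\end{equation}

\emph{Step 2: the weighted energy.} At the points of $Q_{2\lambda}$ with $|x|<\lambda$ and $t>-\lambda^2$ define
\[
B=2^q\Big(1-\frac{x^2}{\lambda^2}\Big)^{-q}\Big(1+\frac t{\lambda^2}\Big)^{-1},\qquad H=\eta h+B,\qquad \mu=H^{1/q}\ge2 .
\]
By \eqref{boot} and direct differentiation,
\begin{equation}\label{sizes}
|u|\le\mu^p,\qquad |\di_x^iB|\le C\lambda^{-1}\mu^{q+i}\ \ (1\le i\le s),\qquad |B_t|\le\lambda^{-2}\mu^{q+2s}.
\end{equation}
Let $G(H)=H^{-5}$ and $E(t)=\frac12\int_{-\lambda}^\lambda G(H)u^2dx$. We claim that
\begin{equation}\label{Eprime}
E'(t)\le C_\eta\lambda^{-3}.
\end{equation}

The weight vanishes to order $5q>s$ at $x=\pm\lambda$, so integration by parts produces no boundary terms. With $F(u)=\int_0^uvf'(v)\,dv$ we get
\begin{align*}
E'={}&\int G'\Big\{\eta\big(uF-\tfrac12u^2f\big)+B_xF+\tfrac12B_tu^2\Big\}\\
&-\int\di_x^s(Gu)\,\di_x^su+\frac\eta2\int\di_x^{s-1}(G'u^2)\,\di_x^su .
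\end{align*}
Here $G'<0$, $|F|\le C|u|^3$, and
\[
uF-\tfrac12u^2f=\frac u2\int_0^uv(u-v)f''(v)\,dv\ge\frac{u^4}{12}.
\]
The second line of $E'$ equals $-\int G(\di_x^su)^2+\int\mathcal R\,\di_x^su$, where $\mathcal R$ is a linear combination of terms
\begin{equation}\label{mono}
\eta^kG^{(j+k)}(H)\prod_{m=1}^j\di_x^{i_m}B\ \prod_{l=0}^k\di_x^{a_l}u
\end{equation}
with $j+k\ge1$, $i_m\ge1$ and $\sum i_m+k+\sum a_l=s$.

Fix $t$. By \eqref{sizes}, $|(1/\mu)_x|\le\eta+C/\lambda\le1/2$, and $1/\mu$ vanishes at $\pm\lambda$. Starting from $0$, we can therefore divide $(-\lambda,\lambda)$ into intervals $I$ of length $1/\mu_I$, where $\mu_I$ is the value of $\mu$ at the inner endpoint, and $\frac23\le\mu/\mu_I\le2$ on $I$. On $I$ write $u(x)=\mu_I^pv(\mu_Ix)$. Then $v$ is defined on a unit interval and $|v|\le C$. Set
\[
X=\|v^{(s)}\|_{L^2},\qquad Y=\|v\|_{L^4},\qquad \omega_I=\mu_I^{3-2q}\le|I| .
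\]
We have $\|v\|_{L^\infty}+\|v\|_{H^s}\le C(X+Y)$. The Gagliardo--Nirenberg--Moser inequality \cite[Ch.~13]{Tay},
\[
\Big\|\prod_{l=0}^kv^{(a_l)}\Big\|_{L^2}\le C\|v\|_{L^\infty}^k\|v\|_{H^s}\qquad\Big(\sum a_l\le s\Big),
\]
bounds this product by $C(X+Y)$ for every $k$. For $k\ge1$ it gives the better bound $C\min\{1,X+Y\}(X+Y)\le C(X+Y^2)$.

By \eqref{sizes}, the term \eqref{mono} is at most $C\eta^k\lambda^{-j}\mu_I^{-5q+p+s}|\prod v^{(a_l)}|$ in absolute value. Also $\di_x^su=\mu_I^{p+s}v^{(s)}$, and $-5q+2(p+s)-1=3-2q$. The terms in the first line of $E'$ scale with the same power of $\mu_I$. Hence the contribution of $I$ to $E'$ is at most $\omega_I$ times
\[
-cX^2-c\eta Y^4+C\eta X(X+Y^2)+\frac C\lambda X(X+Y)+\frac C\lambda Y^3+\frac C{\lambda^2}Y^2 .
\]
Now $C\eta XY^2\le\frac c4X^2+C\eta^2Y^4$. For $\eta$ small and $\lambda$ large, Young's inequality thus bounds the whole expression by $C_\eta\lambda^{-4}$. Since $\sum\omega_I\le2\lambda$, \eqref{Eprime} follows.

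\emph{Step 3: conclusion.} Let $t_*\le0$ be the initial time in the present coordinates. If $t_*\le-\lambda^2$, then $E(t)\to0$ as $t\downarrow-\lambda^2$. Otherwise, admissibility gives $\osc u(\cdot,t_*)\le\lambda^{-p}$ on $[-2\lambda,2\lambda]$, where $h\ge0$. Moving a distance $\lambda$ from $x$ in the direction in which $h$ decreases, we find
\begin{equation}\label{init}
|u(x,t_*)|\le\lambda^{-p}+\frac{h(x,t_*)}\lambda\le\frac{H(x,t_*)}{\eta\lambda},\qquad |x|<\lambda ,
\end{equation}
so $E(t_*)\le C_\eta/\lambda$. In both cases \eqref{Eprime} gives $E\le C_\eta/\lambda$ throughout.

By \eqref{unit}, $H\le C$ in $Q_1$. Hence $\|u(t)\|_{L^2(-1,1)}\le C_\eta\lambda^{-1/2}$ at all times in $Q_1$. Using \eqref{L2Linf} and \eqref{init} we obtain $1=|u(0,0)|\le C_\eta\lambda^{-1/2}$, which bounds $K$.
\end{proof}

In the next two lemmas, cylinders and planes have a common slope $\xi$, and $N\ge1$.

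\begin{lemma}\label{lem:flat}
{\rm(a)} There is $K=K(N)\ge2$ with the following property. Suppose that $Q_{Kr}$ is admissible, that $h\ge P$ on it, and that $h-P\le Nr^{-q}$ at some point of the top of the concentric cylinder $Q_r$. Then $|u-\xi|\le r^{-p}$ on $Q_r$ and $\osc_{Q_r}(h-P)\le r^{-q}$.

{\rm(b)} Suppose that $Q_R$ is admissible, that $h-P\ge-NR^{-q}$ on it, and that $\av{h-P}_r\le Nr^{-q}$ at the vertex for all $r\le R$. Then $|u-\xi|\le C_NR^{-p}$ and $|h-P|\le C_NR^{-q}$ on $Q_{c_NR}$.
\end{lemma}

\begin{proof}
(a) Normalize to $r=1$, and let $\delta>0$ be small. Choose $\eta$ and then $K$ so that $\eta(N+1)+(K_\eta/(K-1))^q\le\delta^{q/p}$. By Theorem \ref{thm:grad}, $|u|\le\delta$ at each point of $Q_1$ where $h\le N+1$. By \eqref{osc} and continuity, this holds on all of $Q_1$, and $\osc_{Q_1}h\le C\delta\le1/2$.

(b) Apply (a) with $2N$, the plane $P-NR^{-q}$ and $r=R/K(2N)$.
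\end{proof}

\begin{lemma}\label{lem:layer}
Let $Q_{2r}$ have its top at time $t$ and not meet the initial line. If
\[
(h-P)(z,\sigma)\ge-N\big(r^{-q}+(t-\sigma)^{-q/2s}\big)\qquad\text{for }(z,\sigma)\in Q_{2r},\ \sigma<t,
\]
then $h-P\ge-C_Nr^{-q}$ on $Q_r$.
\end{lemma}

\begin{proof}
Normalize to $r=1$, and let $d=2-\max\{|z|,|\sigma|^{1/2s}\}$. Suppose that $-hd^q$ has a positive maximum over $Q_2$ at $(z,\sigma)$. Write $-h(z,\sigma)=Z=(2N+2)\varrho^{-q}$. On the cylinder of radius $d/2$ with this vertex we have $h\ge-2^qZ$.

Let $K=K(2^q(2N+2))$. If $K\varrho\le d/2$, then $\varrho\le1$, and Lemma \ref{lem:flat}(a) gives $h(z,\sigma-\varrho^{2s})\le-(2N+1)\varrho^{-q}$. By hypothesis the same value is at least $-2N\varrho^{-q}$, a contradiction. Hence $d<2K\varrho$, and the maximum $Zd^q$ is at most $C_N$.
\end{proof}

\subsection{Comparison with the Hopf--Lax formula}
Let $f^*$ be the Legendre transform of $f$, so that $1/b\le(f^*)''\le1$. For $\sigma<t$ put
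\[
\psi_{x,t}(z,\sigma)=(t-\sigma)f^*\Big(\frac{x-z}{t-\sigma}\Big),\qquad \Phi_{x,t}=h+\psi_{x,t}.
\]
By the Hopf--Lax formula \cite[Ch.~3]{Ev}, the $x$-derivative of $\min_z\Phi_{x,t}(z,\sigma)$ is $\cS_{t-\sigma}u(\sigma)$. Consider the line through $(x,t)$ with speed $f'(\xi)$, and the plane $P$ of slope $\xi$ which vanishes at $(x,t)$. Taylor's formula gives
\begin{equation}\label{taylor}
0\le(\psi_{x,t}+P)(z,\sigma)\le\frac{|x-z-f'(\xi)(t-\sigma)|^2}{2(t-\sigma)} .
\end{equation}
In particular $\psi_{x,t}=-P$ on the line.

The upper bound for $h$ needs only convexity.

\begin{lemma}\label{lem:upper}
If $0\le\sigma<t$ and $|r_1^{2s}-r_2^{2s}|\le t-\sigma$, then
\[
\av h_{r_2}(x,t)\le\av h_{r_1}(z,\sigma)+\psi_{x,t}(z,\sigma)+C(r_1^{-q}+r_2^{-q}).
\]
\end{lemma}

\begin{proof}
Normalize, without rescaling, along the line joining the two points. Then $x=z=0$, the term $\psi_{x,t}(z,\sigma)$ vanishes, and $f(u)\ge u^2/2$. Let
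\[
r(\tau)^{2s}=\min\{r_1^{2s}+\tau-\sigma,\ r_2^{2s}+t-\tau\},
\]
so that $r(\sigma)=r_1$, $r(t)=r_2$ and $|\dot r|\le r^{-p}$. Since $(\rho^{(p)})^2/\rho$ is bounded,
\[
\frac d{d\tau}\av h_{r(\tau)}(0,\tau)=\int\Big[\big(\dot r\,a\rho+(-1)^sr^{-p}\rho^{(p)}\big)u-\rho f(u)\Big]da\le Cr^{-2p}.
\]
As $s>1$, we have $\int_\sigma^tr^{-2p}d\tau\le C(r_1^{-q}+r_2^{-q})$.
\end{proof}

The lower bound rests on Theorem \ref{thm:grad}. Fix $(x,t)$ and write $\Phi=\Phi_{x,t}$.

\begin{lemma}\label{lem:touch}
There is $c_0\in(0,1)$ with the following property. Let $Q_R$ be an admissible cylinder with vertex $(z,\sigma)$, whose axis lies on the line through $(x,t)$, and let $R^{2s}\le t-\sigma$. Suppose that $\Phi\ge\Phi(z,\sigma)-qR^{-q}$ on $Q_R$. Then, with $r=c_0R$,
\[
\Phi\le\Phi(z,\sigma)+r^{-q}\ \text{ on the axis of }Q_r,\qquad \av h_r(z,\sigma)\le h(z,\sigma)+r^{-q}.
\]
\end{lemma}

\begin{proof}
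With $P$ as in \eqref{taylor}, we have $h-P\ge\Phi(z,\sigma)-(q+1)R^{-q}$ on $Q_R$, and $h-P=\Phi$ on the axis. Apply Lemma \ref{lem:flat}(a) with $c_0=1/K(q+1)$.
\end{proof}

\begin{lemma}\label{lem:lower}
There is a constant $A\ge10$ for which the following hold, as long as the solution exists.

{\rm(a)} If $\Phi\ge m$ on $\R\times[t/4,t/2]$, then for $t/4\le\sigma<t$,
\begin{equation}\label{lower}
\Phi(z,\sigma)\ge m-A(t-\sigma)^{-q/2s}.
\end{equation}

{\rm(b)} Let $\ell:\R\to(0,t^{1/2s}]$ be $\frac1A$-Lipschitz and bounded away from zero. Assume that $\osc u_0\le\ell(y)^{-p}$ on $[y-\ell(y),y+\ell(y)]$ for every $y$. Then \eqref{lower} holds for $0\le\sigma<t$, with
\[
m=\min_y\big\{\Phi(y,0)-2A\ell(y)^{-q}\big\}.
\]
\end{lemma}

\begin{proof}
We have $\Phi\to\infty$ as $|z|\to\infty$, locally uniformly in $\sigma$. So if $\Phi$ starts strictly above one of the barriers below and does not remain so, there is a point of contact $(z,\sigma)$ at a first time.

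(a) Use the right side of \eqref{lower} as the barrier. A first contact has $\sigma>t/2$. The barrier decreases in time, so Lemma \ref{lem:touch} applies with $R^{2s}=(t-\sigma)/2$. At time $\sigma-r^{2s}$ the barrier exceeds $\Phi(z,\sigma)$ by $cAR^{-q}$. For large $A$ this is more than $r^{-q}$, a contradiction.

(b) By (a), it is enough to show that $\Phi\ge m$ for $\sigma\le t/2$. Let $y$ be the point at which the line through $(x,t)$ and $(z,\sigma)$ meets the initial line. Use the barrier
\[
m+A\varrho(z,\sigma)^{-q},\qquad \varrho(z,\sigma)=\big(\ell(y)^{2s}+\sigma\big)^{1/2s}.
\]
It lies strictly below $\Phi$ at $\sigma=0$. Suppose that there is a first contact $(z,\sigma)$ with $\sigma\le t/2$. Let $\varrho=\varrho(z,\sigma)$ and $R=\varrho/2$. We check the hypotheses of Lemma \ref{lem:touch}.

First, $R^{2s}\le t/2\le t-\sigma$. If $Q_R$ meets the initial line, then $\sigma\le R^{2s}$, hence $R\le\ell(y)$; so $Q_R$ is admissible. Lines from $(x,t)$ through points of $Q_R$ meet the initial line within $2R=\varrho$ of $y$. Therefore $\varrho(\cdot,\cdot)\le\varrho(1+1/A)$ on $Q_R$, and there
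\[
\Phi\ge m+A\varrho^{-q}(1-q/A)\ge\Phi(z,\sigma)-qR^{-q}.
\]

The lemma now gives $\Phi\le\Phi(z,\sigma)+C\varrho^{-q}$ at the bottom of the axis of $Q_r$. If $\sigma\ge r^{2s}$, the barrier at that point is at least $\Phi(z,\sigma)+cA\varrho^{-q}$. Otherwise the point is $(y,0)$, and
\[
\Phi(y,0)\ge m+2A\ell(y)^{-q}\ge\Phi(z,\sigma)+A\varrho^{-q}.
\]
Both cases are impossible for large $A$.
\end{proof}

From now on $A$ is fixed.

\subsection{The amplitude}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
Normalize so that $\xi=0$ and $\|u_0\|_{L^\infty}=1/2$. Let $\bar h(x,t)=\min_y\Phi_{x,t}(y,0)$ be the inviscid solution. It is Lipschitz in $(x,t)$ with constant $C$. Lemma \ref{lem:lower}(b), with $\ell\equiv1$ and $(x,t)=(z,\sigma+1)$, gives $h\ge\bar h-C$. Lemma \ref{lem:upper} gives $\av h_r\le\bar h+Cr^{-q}$ for $r\le1$.

Every cylinder of radius $1$ is admissible. We apply Lemma \ref{lem:flat}(b) at an arbitrary vertex $(x,t)$, with the constant plane $P=\bar h(x,t)$, and find
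\begin{equation}\label{amp}
|u|\le C,\qquad |h-\bar h|\le C .
\end{equation}
The first bound proves (i), and hence global existence.
\end{proof}

\subsection{The regularizing effect}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Rescale to $t=1$. We compare $h$ with the inviscid solution restarted at time $1/2$,
\[
g(x)=\min_z\Phi_{x,1}(z,\tfrac12).
\]
It satisfies $g''\le2$. Its right derivative $g'(x)$ equals $u(z,\frac12)$ at the point $z=x-\frac12f'(g'(x))$.

\emph{Step 1.} We show that
\begin{align}
\av h_\varrho(x,1)&\le g(x)+C\varrho^{-q}, && 0<\varrho\le\tfrac12,\label{U}\\
\Phi_{x,1}(z,\sigma)&\ge g(x)-C(1-\sigma)^{-q/2s}, && \tfrac14\le\sigma<1.\label{L}
\end{align}
Let $(z,\sigma)$ minimize $\Phi_{x,1}(z,\sigma)+1/\sigma$ over $\R\times(0,\frac12]$, and let $\hat g\le g(x)+2$ be the minimum. Put $R=(\sigma/4)^{1/p}$. Then $R^{2s}\le\sigma/4$, and
\[
\frac1{\sigma-R^{2s}}-\frac1\sigma\le\frac{2R^{2s}}{\sigma^2}\le R^{-q}.
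\]
So Lemma \ref{lem:touch} gives $\av h_r(z,\sigma)\le h(z,\sigma)+r^{-q}$ with $r=c_0R$. Since $r^{-q}=C\sigma^{-q/p}$ and $q<p$, any fixed multiple of $r^{-q}$ is at most $1/\sigma+C$. Lemma \ref{lem:upper} now yields $\av h_\varrho(x,1)\le\hat g+C\varrho^{-q}$, which proves \eqref{U}.

Let $(z',\frac12)$ lie on the segment from $(z,\sigma)$ to $(x,1)$. Lemma \ref{lem:upper} with $r_1=r_2=r$, together with \eqref{taylor}, gives
\[
g(x)\le\av{\Phi_{x,1}}_r(z',\tfrac12)\le\Phi_{x,1}(z,\sigma)+Cr^{-q}+r^2\le\hat g+C .
\]
Thus $\Phi_{x,1}\ge\hat g-4\ge g(x)-C$ on $\R\times[\frac14,\frac12]$, and Lemma \ref{lem:lower}(a) gives \eqref{L}.

\emph{Step 2.} Let $|g''|$ be the total variation measure of $g'$, and define
\[
r(x)=\max\big\{r\le\tfrac14:\ |g''|\big((x-2r,x+2r)\big)\le r^{-p}\big\}.
\]
This function is positive and $\frac12$-Lipschitz. (Scale functions of this type are used for the Navier--Stokes equations in \cite{Y}.) We claim that
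\begin{equation}\label{point}
|u(x,1)-g'(x)|\le Cr(x)^{-p},\qquad |u_x(x,1)|\le Cr(x)^{-2s}.
\end{equation}
Let $r=r(x)$, and let $P$ be the plane of slope $\xi=g'(x)$ with $P(x,1)=g(x)$. Then $|g-P(\cdot,1)|\le2r^{-q}$ on $[x-2r,x+2r]$. Consider cylinders with vertex $(x,1)$ and slope $\xi$. For $(z,\sigma)\in Q_{2r}$, apply \eqref{L} with $z+f'(\xi)(1-\sigma)$ in place of $x$. This gives
\[
(h-P)(z,\sigma)\ge-2r^{-q}-C(1-\sigma)^{-q/2s}.
\]
By Lemma \ref{lem:layer}, $h-P\ge-Cr^{-q}$ on $Q_r$. By \eqref{U} and Lemma \ref{lem:flat}(b), $|u-\xi|\le Cr^{-p}$ on $Q_{cr}$. The interior estimate \eqref{interior} completes the proof of \eqref{point}.

\emph{Step 3.} Let $J=[\alpha,\beta]$ and $J'=\{x\in J: r(x)\le\frac18\}$. For $x\in J'$, the interval $I(x)=(x-3r(x),x+3r(x))$ has $|g''|(I(x))\ge cr(x)^{-p}$. Choose points $x_1,x_2,\dots$ successively, each minimizing $r$ among those $x\in J'$ for which $I(x)$ is disjoint from the intervals already chosen. The process terminates.

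For each $x\in J'$, the interval $I(x)$ meets some $I(x_i)$ with $r(x_i)\le r(x)$, so that $7r(x)\ge r(x_i)+|x-x_i|$. Hence
\begin{align*}
\int_{J'}r^{-2s}dx&\le C\sum_i\int_\R\frac{dx}{(r(x_i)+|x-x_i|)^{2s}}\\
&\le C\sum_ir(x_i)^{-p}\le C|g''|\big((\alpha-1,\beta+1)\big).
\end{align*}
Since $|g''|\le4-g''$ as measures, \eqref{point} implies
\begin{equation}\label{local}
\int_\alpha^\beta\big(|u_x|+|u-g'|\big)(x,1)\,dx\le C\big(\beta-\alpha+1+|g'(\alpha-1)-g'(\beta+1)|\big).
\end{equation}
By (i), $\osc g'\le C\osc u_0$. This proves (ii) if $\osc u_0\ge1$. If $\osc u_0<1$, then (i) and \eqref{interior} give $|u_x(\cdot,1)|\le C$ directly.
\end{proof}

\subsection{The total variation}

\begin{proof}[Proof of Theorem \ref{thm:main}(iii)]
Again let $t=1$, and put $V=\TV(u_0)<\infty$ and $w=u_x$. We shall use \eqref{local} on at most $CV$ unit intervals, and a linear estimate on the rest.

\emph{Step 1: good and bad intervals.} The function
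\[
\ell(y)=\max\big\{r\le1:\ \osc_{[y-Ar,y+Ar]}u_0\le r^{-p}\big\}
\]
satisfies the hypotheses of Lemma \ref{lem:lower}(b). Let
\[
\gamma(x)=\min_y\big\{h_0(y)-2A\ell(y)^{-q}+f^*(x-y)\big\},
\]
let $y(x)$ be the smallest minimizer, and define $v(x)$ by $x=y(x)+f'(v(x))$. As usual for this formula, $y$ is nondecreasing and $\gamma'=v$ almost everywhere.

For $j\in\mathbb Z$ let $V_j$ be the variation of $u_0$ on $[j-A-1,j+A+2]$, so that $\sum V_j\le CV$. Call $j$ \emph{active} if $V_j>1$. On $[j-1,j+2]$ we have $\ell^{-p}\le\max\{1,V_j\}$. Suppose that $y(x)\in[j,j+1)$.
\begin{itemize}
\item If $j$ is inactive, then $\ell=1$ near $y(x)$, and minimality gives $v(x)=u_0(y(x))$.
\item If $j$ is active, then $2A\ell^{-q}$ is $2qV_j$-Lipschitz near $y(x)$, and minimality gives $|v(x)-u_0(j)|\le(2q+1)V_j$. All such $x$ lie in an interval of length $CV_j$.
\end{itemize}
Call $k\in\mathbb Z$ \emph{good} if $\lfloor y(x)\rfloor$ is inactive for all $x\in[k-10,k+10]$, and $\osc v\le1/(4b)$ on this interval. Otherwise call it \emph{bad}. The first condition fails for at most $CV$ integers. If only the second fails, then $u_0$ has variation more than $1/(4b)$ on $[y(k-10),y(k+10)]$. Since $y$ is monotone, it follows that
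\begin{equation}\label{count}
\#\{\text{bad }k\}\le CV .
\end{equation}

Put $\xi_k=v(k)$ and $X_k(\sigma)=(1-\sigma)y(k)+\sigma k$ for $0\le\sigma\le1$. This line has speed $f'(\xi_k)$, and $X_k$ is nondecreasing in $k$. If $k$ is good, then
\begin{equation}\label{sep}
\tfrac34\le X_{j+1}(\sigma)-X_j(\sigma)\le\tfrac54\qquad\text{for }|j-k|\le2 .
\end{equation}So for each $\sigma$, the points $X_k(\sigma)$ with $k$ good are $\frac34$-separated.

\emph{Step 2: bounds near a good line.} Fix a good $k$. Let
\[
\Sigma_n=\{(z,\sigma):\ |z-X_k(\sigma)|\le n,\ 0\le\sigma\le1\},
\]
and let $P$ be the plane of slope $\xi_k$ with $P(k,1)=\gamma(k)$. Then $|\gamma-P(\cdot,1)|\le C$ on $[k-10,k+10]$. Lemma \ref{lem:lower}(b), in which $m=\gamma(x)$, gives $h-P\ge-C(1-\sigma)^{-q/2s}$ on $\Sigma_{10}$. By Lemma \ref{lem:layer} with $r=1/4$, we get $h-P\ge-C$ on $\Sigma_9$.

At the initial time, $(h-P)(y(k),0)=2A$, and $|u_0-\xi_k|\le1$ within distance $A$ of $y(k)$. Lemma \ref{lem:upper}, used along lines parallel to $X_k$, gives $\av{h-P}_r\le Cr^{-q}$ on $\Sigma_8$ for $r\le1$. Since $\lfloor y(k)\rfloor$ is inactive, cylinders of radius $1$ and slope $\xi_k$ with vertex in $\Sigma_8$ are admissible. Lemma \ref{lem:flat}(b) and \eqref{interior} now yield
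\begin{equation}\label{strip}
|u-\xi_k|+|h-P|\le C\ \text{ on }\Sigma_8,\qquad |w|\le C\sigma^{-1/2s}\ \text{ on }\Sigma_7 .
\end{equation}
It follows that $|g-P(\cdot,1)|\le C$ on $[k-7,k+7]$; the upper bound comes from the definition of $g$, and the lower one from \eqref{U}. As $g''\le2$,
\begin{equation}\label{slopes}
|g'-\xi_k|\le C\quad\text{on }[k-6,k+6].
\end{equation}

\emph{Step 3: the bad intervals.} Let $k_1<k_2$ be consecutive good integers with at least one bad integer between them. By \eqref{local} and \eqref{slopes},
\[
\int_{k_1+1}^{k_2}\big(|w|+|u-g'|\big)(x,1)\,dx\le C(k_2-k_1)+C\big|u_0(y(k_1))-u_0(y(k_2))\big| .
\]
Summing, and using \eqref{count} and the monotonicity of $y$, we obtain
\begin{equation}\label{bad}
\sum_{k\text{ bad}}\int_k^{k+1}\big(|w|+|u-g'|\big)(x,1)\,dx\le CV .
\end{equation}

\emph{Step 4: the good intervals.} Let $m_k(\sigma)$ and $m_k^*(\sigma)$ be the integrals of $|w(\cdot,\sigma)|$ over the intervals with center $X_k(\sigma)$ and radii $1$ and $2$. Let $k$ be good. In the frame moving with $X_k$,
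\[
w_t+\big((f'(u)-f'(\xi_k))w\big)_x+\D w=0,
\]
and the drift is bounded on $\Sigma_2$ by \eqref{strip}. So \eqref{L1L1} gives
\begin{equation}\label{volterra}
m_k(\sigma)\le Cm_k^*(0)+C\int_0^\sigma(\sigma-\tau)^{-p/2s}m_k^*(\tau)\,d\tau .
\end{equation}
By \eqref{sep}, $m_k^*\le\sum_{|j-k|\le2}m_j$. We use this when all these $j$ are good. For the other good $k$, of which there are at most $CV$, we use instead the bound $m_k^*(\tau)\le C\tau^{-1/2s}$ from \eqref{strip}. Since $p+1=2s$, the integral in \eqref{volterra} is then at most $C$. By separation, $\sum_{k\text{ good}}m_k^*(0)\le CV$. Thus $m=\sum_{k\text{ good}}m_k$ satisfies
\[
m(\sigma)\le CV+C\int_0^\sigma(\sigma-\tau)^{-p/2s}m(\tau)\,d\tau .
\]
The function $m(\sigma)\le C\|w(\sigma)\|_{L^1}$ is bounded by \S\ref{A1}, and the kernel is integrable. Gronwall's inequality gives
\begin{equation}\label{good}
m(\sigma)\le CV,\qquad 0\le\sigma\le1 .
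\end{equation}
Together with \eqref{bad}, this proves $\|w(1)\|_{L^1}\le CV$.
\end{proof}

\subsection{The applications}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
The estimate in (i) is the second bound in \eqref{amp}, written in the original variables, with $\xi$ the midpoint of the range of $u_0$. By Theorem \ref{thm:main}(i)--(ii), the family $u^\nu(t)$ is relatively compact in $L^1_{loc}$. The estimate identifies its limit.

For (ii) we keep the notation of the preceding proof. We first show that
\begin{equation}\label{onestep}
\|u(1)-g'\|_{L^1}\le CV .
\end{equation}
By \eqref{bad}, only the good intervals remain. For good $k$ let $\bar u_k(\sigma)=\av u_1(X_k(\sigma),\sigma)$. The equation and \eqref{strip} give $|\bar u_k'|\le Cm_k$. Let $x\in[k,k+1]$. Then $|u(x,1)-\bar u_k(1)|\le m_k(1)$. Moreover $g'(x)=u(z,\frac12)$, where $|z-X_k(\frac12)|\le C$ by \eqref{slopes}. Therefore
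\[
|u(x,1)-g'(x)|\le m_k(1)+C\int_{1/2}^1m_k\,d\sigma+\int_{|z-X_k(1/2)|\le C}|w(z,\tfrac12)|\,dz .
\]
Sum over good $k$. The first two terms are controlled by \eqref{good}. The third is controlled by separation and Theorem \ref{thm:main}(iii). This proves \eqref{onestep}.

By scaling, \eqref{onestep} says that $\|u(t)-\cS_{t/2}u(t/2)\|_{L^1}\le Ct^{1/2s}V$ for every $t$. Since $\cS_t$ is an $L^1$ contraction \cite{Kr}, the error $e(t)=\|u(t)-\cS_tu_0\|_{L^1}$ obeys
\[
e(t)\le e(t/2)+Ct^{1/2s}V .
\]
Both $u(t)-u_0$ and $\cS_tu_0-u_0$ tend to zero in $L^1$ as $t\to0$. Iterating and summing the geometric series gives $e(t)\le Ct^{1/2s}V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:higher}]
Normalize so that $\nu=\eps=1$ and $\|u_0\|_{L^\infty}\le M$. Then $M\le1\le t$. By Theorem \ref{thm:main}, $|u|\le CM$ and $\|u_x\|_{L^1}\le CV$ on $[t-\frac12,t]$. By \eqref{smooth},
\[
\|\di_x^nu(t)\|_{L^2}^2\le\|\di_x^nu(t)\|_{L^\infty}\|\di_x^nu(t)\|_{L^1}\le C_nMV .
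\]
Take $\alpha_n=2^{-n}/C_n$. In the periodic case, normalize the mean to zero and use \eqref{per} on $[t-\frac12,t]$.
\end{proof}

\section{Appendix}
We record the standard facts used above, with $\nu=1$. The kernel satisfies
\[
\|\di_x^jk_t\|_{L^1}=C_jt^{-j/2s},\qquad \|\di_x^jk_t\|_{L^2}=C_j't^{-(2j+1)/4s}.
\]
Both are integrable at $t=0$ when $j\le p$.

\subsection{Existence and approximation}\label{A1}
By a solution of \eqref{eqs} we mean a function, bounded on compact time intervals, such that
\[
u(t)=k_t*u_0-\int_0^t\di_xk_{t-\tau}*f(u(\tau))\,d\tau .
\]
The contraction principle gives a unique local solution. It is smooth for $t>0$, and it continues as long as it stays bounded. Boundedness of derivatives, and the property $u_x\in L^1$, propagate from the data over compact intervals of existence.

For general data, we apply the results to mollifications of $u_0$; mollification increases neither the oscillation nor the variation. By Theorem \ref{thm:main}(i) and interior estimates, a subsequence of the solutions converges locally uniformly for $t>0$. The limit solves the integral equation with data $u_0$, and the estimates pass to it by lower semicontinuity.

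\subsection{Interior bounds}
Let $f(0)=f'(0)=0$, and suppose that $|u|\le\Lambda$ on $[-1,1]\times I$, where $|I|\le1$. There $|h(x,t)-\av h_1(0,t)|\le2\Lambda$, and \eqref{hj} gives $|\di_t\av h_1(0,t)|\le C(\Lambda+\Lambda^2)$. Hence
\begin{equation}\label{osc}
\osc_{[-1,1]\times I}h\le C(\Lambda+\Lambda^2).
\end{equation}
The interior $W^{2s,1}_m$ estimates, $m<\infty$, for $h_t+\D h=-f(u)$ (see \cite{So}) then bound $\di_x^jh$ for $1\le j\le p$. After scaling, the case $j=2$ reads as follows. If a cylinder $Q_r$ of slope $\xi$ does not meet the initial line, and $|u-\xi|\le\Lambda r^{-p}$ on it, then at its vertex
\begin{equation}\label{interior}
|u_x|\le C_\Lambda r^{-1}\sup_{Q_r}|u-\xi| .
\end{equation}

\subsection{Localized Duhamel estimates}
Let $w_t+(\beta w)_x+\D w=0$, and let $\zeta$ be a fixed smooth cut-off with $|\beta|\le C$ on its support. Leibniz' rule gives
\[
(\di_t+\D)(\zeta w)=\sum_{j=0}^p\di_x^jF_j,\qquad |F_j|\le C|w|\mathbf 1_{\operatorname{supp}\zeta}.
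\]
If $|\beta|\le C$ on $[-2,2]\times[0,1]$, the $L^1$ bounds on the kernel yield, for $\sigma\le1$,
\begin{equation}\label{L1L1}
\|w(\sigma)\|_{L^1(-1,1)}\le C\|w(0)\|_{L^1(-2,2)}+C\int_0^\sigma\frac{\|w(\tau)\|_{L^1(-2,2)}}{(\sigma-\tau)^{p/2s}}\,d\tau .
\end{equation}
If $|u|\le C$ on a normalized cylinder $Q_1$, take $w=u$ and $\beta=f(u)/u$. The $L^2$ bounds on the kernel yield
\begin{equation}\label{L2Linf}
|u(0,0)|\le C\sup_t\|u(t)\|_{L^2(-1,1)}+C\|u(t_*)\|_{L^\infty(-1,1)} .
\end{equation}
The supremum is over the times in $Q_1$, and the last term is present only if $Q_1$ reaches the initial time $t_*$.

\subsection{Smoothing}
Let $f(u)=u^2/2$. For $t_1<t_2$,
\[
\di_x^{n+1}u(t_2)=\di_xk_{t_2-t_1}*\di_x^nu(t_1)-\frac12\int_{t_1}^{t_2}\di_x^2k_{t_2-\tau}*\di_x^n(u^2)\,d\tau .
\]
Suppose that $|u|\le CM$ with $M\le1$, and $\|u_x\|_{L^1}\le CV$, on $[t-\frac12,t]$. Induction on $n$ over shrinking time intervals gives
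\begin{equation}\label{smooth}
\|\di_x^nu(t)\|_{L^\infty}\le C_nM,\qquad \|\di_x^nu(t)\|_{L^1}\le C_nV,\qquad n\ge1 .
\end{equation}
The same holds for periodic solutions, with norms taken over one period.

\end{document}
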